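\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fI}{\mathfrak i}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\inv}{^{-1}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}

\begin{document}
\title{Averaging quasi-isometries: the classification of polycyclic groups modulo the hypercenter}
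\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that two quasi-isometric unimodular completely solvable Lie groups become isomorphic once the commutator subgroup of the hypercenter is factored out. In particular, Cornulier's classification conjecture holds for every unimodular group whose hypercenter is abelian, for example for every one with trivial center. This classifies the corresponding polycyclic groups up to quasi-isometry.

We start from the recent theorem that quasi-isometries of these groups respect height. The new step turns a height respecting quasi-isometry into an isomorphism, by averaging its translates over one normal subgroup after another.
\end{abstract}

\section{Introduction and statements of classification results}

A finite generating set makes a group into a metric space, in which distance is measured along the edges of the Cayley graph. A left invariant Riemannian metric does the same for a connected Lie group. Both constructions involve a choice, and the choice is invisible to the following relation.

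\begin{definition}
A map $\phi:X\to X'$ of metric spaces is a \emph{quasi-isometry} if there are $\kappa\ge1$ and $C\ge0$ such that $\phi(X)$ is $C$-dense in $X'$ and
\[
\kappa\inv d(x,y)-C\le d(\phi(x),\phi(y))\le\kappa\, d(x,y)+C\qquad(x,y\in X).
\]
\end{definition}

Gromov's program asks two questions about a class of groups: whether it is closed under quasi-isometry, and when two of its members are quasi-isometric. For polycyclic groups of exponential growth, Eskin, Fisher and Whyte opened the way to both with their work on Sol \cite{EFW1,EFW2}; see also \cite{EF}. The first question is answered in the recent preprint \cite{O}, which shows that a finitely generated group quasi-isometric to a polycyclic group is virtually polycyclic. That theorem does not say which polycyclic groups can occur. The present paper is about this second question.

We begin with Lie groups. A simply connected Lie group is \emph{completely solvable} if its adjoint representation is triangular in some real basis. Every connected Lie group is quasi-isometric to a completely solvable one \cite{C1}, and every polycyclic group is quasi-isometric to a unimodular completely solvable one. Cornulier has conjectured that quasi-isometric completely solvable groups are isomorphic \cite[Conjecture 19.113]{C2}. Recall that the \emph{hypercenter} is the last term of the upper central series.

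\begin{theorem}\label{thm:main}
Let $G$ and $G'$ be completely solvable Lie groups with hypercenters $Z$ and $Z'$, and let $G$ be unimodular. If $G$ is quasi-isometric to $G'$, then
\[
G/[Z,Z]\cong G'/[Z',Z'],
\]
and the nilpotent Lie groups $Z$ and $Z'$ are quasi-isometric.
\end{theorem}

\noindent In particular the Lie group $G/Z$ is a quasi-isometry invariant of $G$. When $Z$ is abelian nothing is factored out, and we obtain the following.

\begin{theorem}\label{thm:abelian}
Let $G$ be a unimodular completely solvable Lie group with abelian hypercenter. Then every completely solvable Lie group quasi-isometric to $G$ is isomorphic to $G$.
\end{theorem}

\noindent The hypothesis holds if $G$ has trivial center, or abelian nilradical, or an abelian Cartan subgroup. In the first and third cases the nilradical can have any nilpotency class. The action on it need not be diagonalizable, and $G$ need not split over it.

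To state the result for discrete groups we need the \emph{real shadow} of a simply connected solvable Lie group $S$. This is a completely solvable group $G$ with the following property \cite[Theorem C]{CKLNO}: if $T$ is a maximal compact torus of $\Aut(G)$, then $S$ embeds in $G\rtimes T$ so that every element is uniquely a product of an element of $S$ and an element of $T$. A virtually polycyclic group $\Gamma$ has a finite index subgroup which is a cocompact lattice in some such $S$ \cite[Chapters III and IV]{R}, and hence in $G\rtimes T$. We then call $G$ a \emph{shadow} of $\Gamma$. It is unimodular and quasi-isometric to $\Gamma$.

\begin{theorem}\label{thm:polycyclic}
Let $\Gamma$ be a virtually polycyclic group with a shadow $G$ whose hypercenter is abelian. A finitely generated group is quasi-isometric to $\Gamma$ if and only if one of its finite index subgroups is isomorphic to a cocompact lattice in $G\rtimes T$.
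\end{theorem}

Here is a concrete case. Let $\Lambda\neq1$ be a lattice in a simply connected nilpotent Lie group with Lie algebra $\fn$. An automorphism $A$ of $\Lambda$ is \emph{Anosov} if it has no eigenvalue of modulus one on $\fn$. The real Jordan decomposition gives $A=A_e\exp\delta_A$, where $A_e$ is elliptic and $\delta_A$ is a derivation with real eigenvalues that commutes with $A_e$.

\begin{corollary}\label{cor:anosov}
Let $A$ and $A'$ be Anosov automorphisms of $\Lambda$ and $\Lambda'$. Then $\Lambda\rtimes_A\Z$ is quasi-isometric to $\Lambda'\rtimes_{A'}\Z$ if and only if some isomorphism $\fn\to\fn'$ conjugates $\delta_A$ to a nonzero multiple of $\delta_{A'}$.
\end{corollary}

\noindent This settles, for these groups, the classification asked for by Farb and Mosher in \cite[Problem 14]{FM2}.

We do not prove the whole of Cornulier's conjecture. For non-unimodular groups we treat only height respecting quasi-isometries. We also say nothing new about nilpotent groups, where $Z=G$. (A solution for finitely generated nilpotent groups is claimed in \cite{Das}; it is not used here.) Any further progress on $[Z,Z]$ has to face the nilpotent problem, since an arbitrary nilpotent group can occur as a direct factor of $G$.

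The closest earlier result is the theorem of Farb and Mosher that a height respecting quasi-isometry between groups $\R^n\rtimes\R$ preserves the absolute Jordan form, up to powers \cite{FM1}. Reiter Ahlin found related invariants for nilpotent-by-cyclic groups \cite{A}. Peng described the quasi-isometries of nondegenerate unimodular groups $\R^n\rtimes\R^k$ \cite{Pe}. Rigidity and classification results for various groups of Sol type are in \cite{Dy,DFX,Fe}, and further families are distinguished in \cite{GP}.

Several ideas in our proof have a history. Shadowing of vertical lines is used in this context in \cite{FM1}, and invariant measures on spaces of quasi-isometries were introduced by Shalom \cite{Sh}. The special role of the slowest directions, and the passage from a subgroup to its normalizer, come from work on negatively curved groups \cite{CP,LX}. Amenability is used to remove shears from uniform groups of boundary maps in \cite{DX,DFX}. What is new here is a normal subgroup along which a limit of the map is exactly affine, together with an order of averaging that never requires an averaged map to be lifted.

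\section{Height respecting quasi-isometries}

From now on all Lie groups are completely solvable and all subgroups are closed and connected. Lie algebras are denoted by the corresponding gothic letters.

A \emph{height function} on $G$ is a surjective homomorphism $\pi:G\to W$ to a real vector space whose kernel $M$ is nilpotent. The \emph{canonical} height function is the quotient by the nilradical, whose Lie algebra is the common kernel of the diagonal characters of $\ad$. We allow other height functions because they appear on quotients of $G$. We write $Z=Z(G,\pi)$ for the intersection of $M$ with the hypercenter. For the canonical height function this is the whole hypercenter. Objects attached to a second group $G'$ carry a prime.

\begin{definition}[Height Respecting Map, Level Map]
A quasi-isometry $\phi:G\to G'$ is \emph{height respecting} if $\pi'\circ\phi-A\circ\pi$ is bounded for some linear isomorphism $A:W\to W'$. It is a \emph{level map} if $W'=W$ and $\pi'\circ\phi=\pi$.
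\end{definition}

\noindent Once $W'$ is identified with $W$ through $A$, a height respecting map is at bounded distance from a level map. We use two results from \cite[\S1]{O}.

\begin{theorem}[\cite{O}]\label{thm:O}
\
\begin{itemize}
\item[(a)] Let $G$ be unimodular and let $\pi$ be its canonical height function. For every quasi-isometry $F:G\to G$ there is $A\in GL(W)$ such that $\pi\circ F-A\circ\pi$ is bounded.
\item[(b)] A finitely generated group quasi-isometric to a virtually polycyclic group is virtually polycyclic.
\end{itemize}
\end{theorem}

\noindent These are needed only in \S\ref{sec:deduction}. The rest of the paper proves the next theorem, which is independent of \cite{O} and does not assume unimodularity.

\begin{theorem}\label{thm:level}
If there is a level map $G\to G'$, then there is a height preserving isomorphism $G/[Z,Z]\to G'/[Z',Z']$, and $Z$ is quasi-isometric to $Z'$.
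\end{theorem}

The proof interpolates between a quasi-isometry and an isomorphism by means of the following notion.

\begin{definition}[Affine Along a Subgroup]
Let $K$ be normal in $G$. A map $\phi:G\to G'$ is \emph{affine along $K$} if there is an isomorphism $D$ from $K$ onto a normal subgroup $K'$ of $G'$ such that
\[
\phi(kx)=D(k)\phi(x)\qquad(k\in K,\ x\in G).
\]
\end{definition}

In Step~I we find subgroups whose cosets a level map must preserve. In Step~II we show that if $Z=1$ then, after passing to limits and making bounded changes, the map is affine along a nontrivial normal subgroup. In Step~III we show that a map which is affine along $K$, and which is affine along $I/K$ on the quotient, can be averaged to a map that is affine along $I$. Alternating Steps~II and~III gives the isomorphism.

\section{Geometry of the model spaces}

This section collects the facts about $G$ and about level maps that are used in all three steps. The letter $B$ denotes a bounded set, which may change from line to line. A subset $E$ of a group is a \emph{net} if $EB$ is the whole group for some $B$.

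\subsection{Roots and Cartan subgroups}\label{sec:roots}

The exponential map of $G$ is a diffeomorphism. So subgroups correspond to subalgebras, homomorphic images of subgroups are closed, and $G$ has no nontrivial compact subgroup. Since $\ad\eta$ has real eigenvalues, it is a polynomial in $\Ad(\exp\eta)$. Hence normalizers are connected.

Fix a Cartan subgroup $H$, and let $\fg=\bigoplus_\alpha\fg_\alpha$ be the decomposition into generalized eigenspaces of $\fh$, with $\fg_0=\fh$. The diagonal characters of $\ad$ vanish on $\fm$, so the \emph{roots} $\alpha$ are linear forms on $W$. We write $\alpha(g)$ for $\alpha(\pi(g))$. An element $h\in H$ acts on $\fg_\alpha$ as $e^{\alpha(h)}$ times a unipotent matrix, upper triangular in a fixed basis. We have $\fg_\alpha\subset\fm$ for $\alpha\ne0$, so $G=HM$. Every ideal is the sum of its intersections with the $\fg_\alpha$. In a quotient of $G$ we use the image of $H$ as Cartan subgroup.

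Any chain of normal subgroups refines to a \emph{flag}, that is, a chain of normal subgroups with one dimensional quotients. The group $G$ acts on each of these quotients by $e^\beta$ for a root $\beta$, and so $M$ acts trivially. In particular, every nontrivial normal subgroup of $G$ inside $M$ contains a one dimensional normal subgroup. We call such a subgroup a \emph{normal line}. It is central in $M$.

The \emph{core} of a subgroup $U\subset M$ is the intersection of its $M$-conjugates. If $H$ normalizes $U$, the core is the largest normal subgroup of $G$ contained in $U$. Put $M_0=M\cap H$. An ideal lies in the hypercenter exactly when all of its roots vanish. Hence
\[
Z\text{ is the core of }M_0 .
\]
It follows that $Z(G/Z,\pi)=1$, and that normal lines have nonzero roots when $Z=1$.

A finite sum $\sum_jp_j(t)e^{\lambda_jt}$, with $p_j$ polynomial and $\lambda_j$ real, will be called an \emph{exponential polynomial}. If it is bounded on $\R$ then it is constant.

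\begin{lemma}\label{lem:fixed}
Let $G$ act on a finite dimensional real vector space by triangular matrices. If $\{g\inv w:g\in E\}$ is bounded for some net $E$, then $G$ fixes $w$.
\end{lemma}

\begin{proof}
The whole orbit of $w$ is bounded, and its coordinates along each one parameter subgroup are exponential polynomials.
\end{proof}

\begin{lemma}\label{lem:central}
Suppose $Z=1$. Let $\fj\subset\fm$ be an ideal of $\fg$ such that $\fj_0=\fj\cap\fh$ commutes with $\fj\cap\fg_\beta$ for all $\beta\neq0$. Then $\fj_0$ is central in $\fj$.
\end{lemma}

\begin{proof}
For $\beta\neq0$ we have $[\fg_\beta,\fj_0]\subset\fj\cap\fg_\beta$, so $\fg_\beta$ commutes with $[\fj_0,\fj_0]$ by the Jacobi identity. Also $\fh$ normalizes $[\fj_0,\fj_0]$. Thus $[\fj_0,\fj_0]$ is an ideal contained in $\fm_0$, and it vanishes.
\end{proof}

Choose $v\in W$ on which no nonzero root of $G$ or $G'$ vanishes. Let $a^s$, $s\in\R$, be a one parameter subgroup of $H$ with $\pi(a)=v$. Define subgroups $N_\pm$ and $P_\pm=N_\pm H$ by
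\[
\fn_\pm=\bigoplus_{\pm\alpha(v)>0}\fg_\alpha,\qquad\fp_\pm=\fh\oplus\fn_\pm .
\]
Then $P_+\cap P_-=H$. For $g\in G$, let $Q_\pm(g):\fp_\pm\to\fn_\mp$ be $\Ad(g)$ followed by the projection along $\fp_\pm$.

\begin{lemma}[Expansivity]\label{lem:expansive}
\
\begin{itemize}
\item[(a)] $Q_\pm(g)=0$ if and only if $g\in P_\pm$.
\item[(b)] Let $B\subset H$ be bounded. There are $C,\epsilon>0$ with the following property. Suppose $g_{n+1}=h_n\inv g_n\tilde h_n$ for $n\in\Z$, where $h_n,\tilde h_n\in B$ have height $v$. Then
\[
\|Q_\pm(g_0)\|\le Ce^{-\epsilon n}\|\Ad(g_{\pm n})\|\qquad(n\ge0).
\]
\end{itemize}
In particular, in (b), if $\|\Ad(g_{\pm n})\|\le e^{o(n)}$ then $g_0\in P_\pm$. If this holds for both signs then $g_0\in H$.
\end{lemma}

\begin{proof}
(a) The condition says that $g$ normalizes $\fp_\pm$. This subalgebra is its own normalizer, because it contains $\log a$ and $\ad(\log a)$ is invertible on $\fn_\mp$.

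(b) We treat the upper sign. Put $h=h_0\cdots h_{n-1}$ and $\tilde h=\tilde h_0\cdots\tilde h_{n-1}$. Then
\[
Q_+(g_0)=\Ad(h)|_{\fn_-}\circ Q_+(g_n)\circ\Ad(\tilde h)\inv|_{\fp_+}.
\]
A product of $n$ bounded unipotent upper triangular matrices has norm at most polynomial in $n$. So the first factor is exponentially small and the last is at most polynomially large.
\end{proof}

\subsection{Polynomials and nets}

The next lemma says that an element of $M$ is determined, up to bounded error and modulo the core of $U$, by what it does to boundedly many cosets of $U$. Distances are measured in $M$.

\begin{lemma}\label{lem:poly}
Let $U\subset M$ be a subgroup with core $K$.
\begin{itemize}
\item[(a)] Every bounded orbit of a subgroup of $M$ in $M/U$ is a point.
\item[(b)] For every $\rho$ there is $R$ with the following property. Call $E\subset M$ \emph{ample} if its $\rho$-neighborhood contains the ball of radius $R$ about $1$. Then for each bounded $B$, the set of $m\in M$ such that $mE\subset BU$ for some ample $E$ is bounded modulo $K$.
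\end{itemize}
\end{lemma}

\begin{proof}
Malcev coordinates give a polynomial map $p:M\to\R^q$ that induces a homeomorphism $M/U\to\R^q$ \cite[\S1.2]{CG}. Bounded polynomials are constant, which proves (a).

For (b) we first show that a nonzero polynomial $P$ on $M$ cannot vanish on a net. Write $\fm=\bigoplus V_j$, where $V_j$ is a complement to the $(j+1)$st term of the lower central series in the $j$th. Let $\delta_t$ multiply $V_j$ by $t^j$, in exponential coordinates. By the Campbell--Hausdorff formula, $\delta_t\inv(\delta_t(m)b)\to m$ as $t\to\infty$, uniformly for $b\in B$. So if $P_w$ is the part of $P$ of top weighted degree $w$, then $t^{-w}P(\delta_t(m)b)\to P_w(m)$ uniformly in $b$. Choosing $m$ with $P_w(m)\neq0$, we see that $P$ has no zero in $\delta_t(m)B$ for large $t$.

The maps $p_m(g)=p(mg)$ span a finite dimensional space $\mathcal P$ of polynomial maps, on which $M$ acts unipotently. Fix a norm on $\mathcal P$. We claim that there are $R$ and $C$ such that $\|P\|\le C\sup_E|P|$ for all $P\in\mathcal P$ and all ample $E$. Otherwise, letting $R$ and $C$ tend to infinity and passing to a limit, we would find $P$ of norm one with a zero within distance $\rho$ of every point.

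If $mE\subset BU$ then $p_m$ is bounded on $E$, so $p_m$ lies in a bounded subset of $\mathcal P$ depending only on $B$. The stabilizer of $p$ is $K$. Orbits of unipotent groups are closed \cite[\S3.1]{CG}, so $m\mapsto p_m$ is a proper map on $M/K$.
\end{proof}

\subsection{Translates and quotients}\label{sec:translates}

We make no regularity assumption on maps. The \emph{cocycle} of $\phi:G\to G'$ is
\[
c(g,x)=\phi(x)\inv\phi(xg),\qquad\text{so that}\quad c(g_1g_2,x)=c(g_1,x)\,c(g_2,xg_1).
\]
The map $\phi$ is coarsely Lipschitz if and only if $c(B\times G)$ is bounded for every bounded $B$. It is a quasi-isometry if and only if, in addition, $\phi(G)$ is a net and a bound on $c(g,x)$ implies a bound on $g$. A level map $\phi$ has a quasi-inverse $\phi'$ which is a level map, and we denote its cocycle by $c'$. Using $\phi'$, one sees that there is a $\rho$ such that, whatever the radius $R$ in Lemma~\ref{lem:poly},
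\begin{equation}\label{eq:ample}
\text{for some bounded }B_1\subset M,\quad c(B_1,x)\text{ is ample in }M'\text{ for all }x.
\end{equation}

The \emph{translates} of $\phi$ are the maps $\phi_x=c(\cdot,x)$. The \emph{hull} of $\phi$ is the closure of the set of translates under pointwise convergence. It is a compact Hausdorff space of level maps with uniform constants, and $G$ acts on it by the homeomorphisms $\psi\mapsto\psi_g$. A level map is \emph{derived} from $\phi$ if it is obtained by finitely many steps, each of which passes either to an element of the hull or to a level map at bounded distance.

\begin{definition}[Matched Pair]
Let $K\subset M$ and $K'\subset M'$ be normal in $G$ and $G'$. A level map \emph{matches} $(K,K')$ if, for every set of pairs $(g,x)$, the elements $g$ are bounded modulo $K$ exactly when the elements $c(g,x)$ are bounded modulo $K'$. If also $c(K\times G)\subset K'$, we say that it \emph{descends} to $G/K$.
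\end{definition}

\noindent By the cocycle identity, $(K,K')$ is matched if and only if $c(K\times G)$ is bounded modulo $K'$ and $c'(K'\times G')$ is bounded modulo $K$. The pairs $(1,1)$ and $(M,M')$ are always matched. A map that descends induces a level map $\bar\phi:G/K\to G'/K'$, and its translates restrict to quasi-isometries $K\to K'$.

\begin{lemma}\label{lem:matched}
Suppose that $\phi$ matches $(K,K')$ and $(I,I')$.
\begin{itemize}
\item[(a)] Every map derived from $\phi$ matches $(K,K')$.
\item[(b)] The map $\phi$ matches $(K\cap I,K'\cap I')$.
\item[(c)] We have $I\subset K$ if and only if $I'\subset K'$.
\item[(d)] Some level map at bounded distance from $\phi$ descends to $G/K$. It can be taken to be Borel.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) holds because the bounds in the definition are uniform in $x$. Part (b) holds because $G/(K\cap I)$ is a closed subgroup of $G/K\times G/I$.

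For (c), suppose $I\subset K$. Each element of $I'$ is uniformly close to some $c(g,1)$. These $g$ are bounded modulo $I$, hence modulo $K$. So $I'$ is bounded modulo $K'$, which forces $I'\subset K'$. The converse is symmetric.

For (d), first make $\phi$ Borel by a bounded change. Let $\sigma:G/K\to G$ and $\sigma':M'/K'\to M'$ be continuous sections. The required map is $x\mapsto\phi(x)\,\sigma'\big(\phi(x)\inv\phi(\sigma(xK))K'\big)$.
\end{proof}

Suppose now that $\phi$ is affine along $K$. Then $D_x=c(\cdot,x)|_K$ is an isomorphism $K\to K'$. Identifying homomorphisms with their derivatives, we have
\begin{equation}\label{eq:Dx}
D_x=\Ad(\phi(x))\inv D\Ad(x),\qquad D_{xg}=\Ad(c(g,x))\inv D_x\Ad(g).
\end{equation}

\begin{lemma}\label{lem:affine}
Let $\phi$ be coarsely Lipschitz and affine along $K\subset M$, with $\pi'\circ\phi=\pi$. Let $\bar\phi:G/K\to G'/K'$ be the induced map.
\begin{itemize}
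\item[(a)] The $D_x$ lie in a compact set of isomorphisms.
\item[(b)] The map $\phi$ is a level map if and only if $\bar\phi$ is.
\item[(c)] In that case, every map derived from $\bar\phi$ is induced by a level map that is affine along $K$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The $D_x$ are bounded because $\phi$ is coarsely Lipschitz. By \eqref{eq:Dx}, $\det D_x=e^{\chi(\pi(x))}\det D$ for a linear form $\chi$. Boundedness forces $\chi=0$, so the $D_x\inv$ are bounded too.

(b) The image of $\phi$ is $K'$-invariant, so it is a net exactly when the image of $\bar\phi$ is. Suppose $\bar\phi$ is a level map and $c(g,x)$ is bounded. Then $g=kb$ with $k\in K$ and $b$ bounded. So $D_x(k)$ is bounded, and hence so is $k$. Conversely, suppose $\phi$ is a level map and $c(g,x)=k'b'$ with $k'\in K'$ and $b'$ bounded. For $k=D_x\inv(k')$ we have $c(k\inv g,xk)=b'$, so $k\inv g$ is bounded.

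(c) A bounded change of $\bar\phi$ multiplies it on the right by a bounded function $G/K\to M'/K'$. Lift this to a bounded function $G/K\to M'$ and multiply $\phi$ by the lift. Next, the hull of $\phi$ maps onto the hull of $\bar\phi$, by compactness. Its elements are affine along $K$, by (a) and the identity $\phi_x(kg)=D_x(k)\phi_x(g)$.
\end{proof}

\section{Step I}

A level map is \emph{straight} if $c(H\times G)\subset H'$, that is, if it sends left cosets of $H$ into left cosets of $H'$. In this section we prove the following theorem and use it to produce matched pairs.

\begin{theorem}\label{thm:straight}
Every level map is at bounded distance from a straight one. If the given map descends to $G/I$, the straight one can be chosen to descend as well. If $\phi$ and its quasi-inverse $\phi'$ are straight, then:
\begin{itemize}
\item[(i)] $c(P_\pm\times G)\subset P'_\pm$.
\item[(ii)] If $g_k\to1$ and $x_k\in G$ are arbitrary, every limit point of $c(g_k,x_k)$ lies in $H'$.
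\item[(iii)] $\phi'\phi(x)\in xM_0$ and $\phi\phi'(x')\in x'M_0'$. So $\phi$ and $\phi'$ induce inverse bijections between $G/H$ and $G'/H'$, and $c(H,x)$ is a net in $H'$ for each $x$.
\end{itemize}
\end{theorem}

\subsection{Straightening}

\begin{proof}[Proof of Theorem \ref{thm:straight}]
Take a flag $M'=J_0\supset J_1\supset\dots\supset J_r=1$, passing through $I'$ if $I$ is given. We arrange by induction on $j$ that $c(a,x)\in H'J_j$ for all $x$. This is automatic for $j=0$.

Let $e\in\fg'_\beta$ span $\fj_j$ modulo $\fj_{j+1}$. If $\beta=0$ then $H'J_j=H'J_{j+1}$ and there is nothing to do. Otherwise
\[
c(a,x)\equiv\exp(f(x)e)\,h(x)\pmod{J_{j+1}},
\]
where $h(x)\in H'$ has height $v$ and $f$ is a uniquely determined bounded function. Replacing $\phi(x)$ by $\phi(x)\exp(w(x)e)$ replaces $f(x)$ by $f(x)-w(x)+e^{\beta(v)}w(xa)$. This vanishes for the bounded function
\[
w(x)=\sum_{n\ge0}e^{n\beta(v)}f(xa^n)\quad\text{or}\quad w(x)=-\sum_{n<0}e^{n\beta(v)}f(xa^n),
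\]
according as $\beta(v)<0$ or $\beta(v)>0$. Suppose $\phi$ descends to $G/I$. Either $J_{j+1}\supset I'$, and then $w$ is constant on cosets of $I$, or else $e\in\fI'$. In both cases the new map descends.

We now have $c(a,x)\in H'$ for all $x$. For $g,x\in G$, the sequence
\begin{equation}\label{eq:sequence}
\phi(xa^n)\inv\phi(xga^n)=c(a^{-n}ga^n,xa^n),\qquad n\in\Z,
\end{equation}
satisfies the recursion in Lemma~\ref{lem:expansive}(b), and its term of index $0$ is $c(g,x)$.

If $g\in N_+$ then $a^{-n}ga^n\to1$ as $n\to+\infty$. If $g\in H$ then $a^{-n}ga^n$ has length $o(n)$ in the nilpotent group $H$. Indeed, the coefficient of $n^j$ in its logarithm lies in the $(j+1)$st term of the lower central series. So for $g\in P_+$ the element \eqref{eq:sequence} has length $o(n)$, and its adjoint has norm at most $e^{o(n)}$. Hence $c(g,x)\in P'_+$. The same argument applies to $P_-$. This proves (i), and shows that $\phi$ is straight.

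In (ii), for fixed $n$ and large $k$ the elements $a^{\mp n}g_ka^{\pm n}$ lie in the unit ball. Lemma~\ref{lem:expansive} gives $\limsup_k\|Q_\pm(c(g_k,x_k))\|\le Ce^{-\epsilon n}$ with $C$ independent of $n$. Now let $n\to\infty$.

For (iii), write $\phi'\phi(x)=xw(x)$, where $w:G\to M$ is bounded. Since $\phi'\phi$ is straight, $w(xa)=a\inv w(x)h(x)$ with $h(x)\in H$ bounded and of height $v$. Lemma~\ref{lem:expansive}, applied to $w(xa^n)$, gives $w(x)\in H$. The other composition is symmetric. Finally, for $h'\in H'$ the point $\phi'(\phi(x)h')$ has the form $xh$ with $h\in H$, and $c(h,x)$ is uniformly close to $h'$.
\end{proof}

\subsection{Normalizers and cores}

In this subsection $\phi$ and $\phi'$ are straight and quasi-inverse to each other. Let $U\subset M$ and $U'\subset M'$ be subgroups normalized by $H$ and $H'$. We say that $(U,U')$ is \emph{preserved} if
\[
c(U\times G)\subset U'\qquad\text{and}\qquad c'(U'\times G')\subset U .
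\]
For example, $(M_0,M_0')$ and $(M\cap P_\pm,M'\cap P'_\pm)$ are preserved.

\begin{proposition}\label{prop:preserved}
If $(U,U')$ is preserved, then the pair of their normalizers in $M$ and $M'$ is preserved, and the pair of their cores is matched.
\end{proposition}

\begin{proof}
First, $c(U,x)$ is a net in $U'$. Indeed, for $u'\in U'$ we have $\phi'(\phi(x)u')\in xwU=xUw$ with $w\in M_0$ bounded. So $\phi(x)u'$ is uniformly close to $\phi(xU)$.

Let $g\in M$ normalize $U$. For $u\in U$ and $u_1=gug\inv$,
\[
c(g,x)\,c(u,xg)=c(u_1,x)\,c(g,xu_1)\in U'B ,
\]
with $B$ independent of $u$. Hence $c(g,x)U'\subset U'B$ for a larger $B$. Thus the $U'$-orbit of $c(g,x)\inv U'$ in $M'/U'$ is bounded. By Lemma~\ref{lem:poly}(a) it is a point, so $c(g,x)$ normalizes $U'$.

Let $K$ and $K'$ be the cores. For $k\in K$ and $g\in M$,
\[
c(k,x)\,c(g,xk)=c(g,x)\,c(g\inv kg,xg)\in c(g,x)U'.
\]
With $B_1$ as in \eqref{eq:ample}, this gives $c(k,x)\inv c(B_1,x)\subset BU'$, where $B=c(B_1\times G)$. By Lemma~\ref{lem:poly}(b), $c(K\times G)$ is bounded modulo $K'$.

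Both arguments apply equally to $\phi'$.
\end{proof}

\begin{corollary}\label{cor:Z}
Every level map matches $(Z,Z')$. In particular $Z$ is quasi-isometric to $Z'$, and $Z=1$ if and only if $Z'=1$.
\end{corollary}

\begin{proof}
Straighten the map and its quasi-inverse, and take the cores of $M_0$ and $M_0'$. The last assertions follow from Lemma~\ref{lem:matched}.
\end{proof}

We will also need to pass information about a one parameter subgroup from $\phi$ to $\phi'$.

\begin{lemma}\label{lem:inverse}
Let $X\in\fm$, and let $X'\in\fm'$ be centralized by $M_0'$. If $c(\exp tX,x)\in\exp(tX')H'$ for all $t$ and $x$, then $c'(\exp tX',x')\in\exp(tX)H$ for all $t$ and $x'$.
\end{lemma}

\begin{proof}
Put $x=\phi'(x')$. Then $\phi(x)\in x'M_0'$, so $\phi(x\exp tX)H'=x'\exp(tX')H'$. Apply the bijection $G'/H'\to G/H$ induced by $\phi'$.
\end{proof}

\section{Step II}

Throughout this section we assume that $Z=1$ and $M\ne1$. Then $Z'=1$ as well, by Corollary~\ref{cor:Z}. Our goal is:

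\begin{theorem}\label{thm:steptwo}
Let $\phi:G\to G'$ be a level map. There is a nontrivial abelian normal subgroup $K\subset M$ with $Z(G/K,\pi)=1$ such that some map derived from $\phi$ is affine along $K$.
\end{theorem}

\noindent{\bf Remark.} One cannot expect a derived map to be affine along all of $M$. Let $\R$ act on $\R^2$ with weights $1$ and $2$. Any $\frac12$-H\"older function $f$ gives a level map of $\R^2\rtimes\R$ through the shear $(x,y)\mapsto(x+f(y),y)$, and for a Weierstrass function the oscillation survives in every limit. Such shears are removed in Step~III.
\medskip

We work inside a matched normal subgroup $I$ of least dimension. The ergodic theorem shows that the map can be made linear along the most slowly expanded direction of $I$. Minimality forces this direction to be central in $I$. Its conjugates therefore commute, and adding them up gives linearity along a normal line.

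\subsection{A minimal matched pair}\label{sec:minimal}

Among all pairs $(I,I')$ with $I\neq1$ that are matched by some map derived from $\phi$, choose one with $\dim I$ minimal. Replace $\phi$ by a derived map that matches it. We may assume that $\phi$ and $\phi'$ are straight and descend to $G/I$ and $G'/I'$. These assumptions remain in force if $\phi$ is replaced by an element of its hull and $\phi'$ is chosen again.

\begin{lemma}\label{lem:minimal}
Let $(U,U')$ be preserved.
\begin{itemize}
\item[(a)] If $U\cap I$ contains a normal line, then $I\subset U$ and $I'\subset U'$.
\item[(b)] In any case $I$ normalizes $U$, and $I'$ normalizes $U'$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $K,K'$ be the cores. By Proposition~\ref{prop:preserved} and Lemma~\ref{lem:matched}(b), the pair $(K\cap I,K'\cap I')$ is matched. As $K\cap I\ne1$, minimality gives $I\subset K$. Then $I'\subset K'$ by Lemma~\ref{lem:matched}(c).

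(b) Normal lines are central in $M$, so (a) applies to the pair of normalizers.
\end{proof}

The group $I$ contains a normal line, whose root is nonzero. Changing the sign of $v$ if necessary, we assume that the line lies in $N_+$. Lemma~\ref{lem:minimal}(a) gives $I\subset P_+$ and $I'\subset P'_+$.

Put $I_0=I\cap H$ and $I_+=I\cap N_+$. The pair $(I_0,I_0')$ is preserved, so $I$ normalizes $I_0$. For $\beta\ne0$ this gives $[\fI_0,\fI\cap\fg_\beta]\subset\fI_0\cap\fg_\beta=0$. By Lemma~\ref{lem:central}, $I_0$ is central in $I$. The same holds in $G'$, and so
\[
I=I_+\times I_0,\qquad I'=I'_+\times I'_0 .
\]
For $i\in I$ write $c(i,x)=c_+(i,x)\,c_0(i,x)$ accordingly. Both factors satisfy the cocycle identity on $I$. For $h\in H$ we have $c(i,x)c(h,xi)=c(h,x)c(h\inv ih,xh)$ in $I'_+\rtimes H'$. The two components of this equation are
\begin{align}
c_+(i,x)&=c(h,x)\,c_+(h\inv ih,xh)\,c(h,x)\inv,\label{eq:plus}\\
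c_0(i,x)&=c(h,x)\,c_0(h\inv ih,xh)\,c(h,xi)\inv.\label{eq:zero}
\end{align}
By \eqref{eq:zero}, $c(h,xi)$ and $c(h,x)$ agree modulo $I_0'$. So they act in the same way on $I'_+$.

\subsection{The slowest direction}

\begin{proposition}\label{prop:slow}
After replacing $\phi$ by an element of its hull, there are nonzero eigenvectors $X\in\fI_+$ of $H$ and $X'\in\fI'_+$ of $H'$ such that
\[
c_+(\exp tX,x)=\exp tX'\qquad(t\in\R,\ x\in G).
\]
Moreover $X$ is central in $\fI$, and $X'$ is central in $\fI'$.
\end{proposition}

\begin{proof}
Let $\lambda>0$ be the least value of $\alpha(v)$, as $\alpha$ ranges over the roots occurring in $\fI_+$ or in $\fI'_+$. Assume for now that it is attained by a root $\alpha$ of $\fI_+$. Let $X\in\fI\cap\fg_\alpha$ be a nonzero eigenvector of $H$, and put $u_t=\exp tX$.

Since $G$ is solvable, it is amenable as a discrete group. So the hull of $\phi$ carries an invariant Radon probability measure $\mu$. Let $\Omega$ be its support. For $y\in\Omega$ we write $yg$ for the translate $y_g$, and we put $c(g,y)=y(g)$. This is continuous in $y$, and \eqref{eq:plus} and \eqref{eq:zero} hold with $y$ in place of $x$. Put $\gamma(t,y)=c_+(u_t,y)$.

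\medskip\noindent{\it Linearity.} We claim that
\begin{equation}\label{eq:claim}
\gamma(t,yu_t)=\gamma(t,y)\qquad(t>0,\ y\in\Omega).
\end{equation}
Intersecting a flag with $I'_+$ gives an $H'$-invariant central series $I'_+=J_0\supset J_1\supset\cdots$ with one dimensional quotients. Suppose \eqref{eq:claim} holds modulo $J_j$. Let $e\in\fg'_\beta$ span $\fj_j$ modulo $\fj_{j+1}$, and define $b(t,y)\in\R$ by
\[
\gamma(t,yu_t)\equiv\gamma(t,y)\exp(b(t,y)e)\pmod{J_{j+1}}.
\]
Let $n=e^{\lambda s}$ be a positive integer, so that $u_{nt}a^s=a^su_t$. Equation \eqref{eq:plus}, with the remark after it, gives $b(nt,y)=e^{s\beta(v)}b(t,ya^s)$. Since $\beta(v)\ge\lambda$ and $\mu$ is invariant,
\begin{equation}\label{eq:superlinear}
\|b(nt,\cdot)\|_{L^2(\mu)}\ge n\,\|b(t,\cdot)\|_{L^2(\mu)}.
\end{equation}

On the other hand, fix $t$ and let $\mathcal T$ be the unitary operator $\mathcal Tf(y)=f(yu_t)$. Using a continuous section of $I'_+\to I'_+/J_j$, write
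\[
\gamma(t,y)\equiv\sigma(y)\exp(f(y)e)\pmod{J_{j+1}},
\]
where $f$ is continuous and $\sigma(y)$ depends only on $\gamma(t,y)J_j$. By the induction hypothesis $\sigma(yu_t)=\sigma(y)$. The cocycle identity then gives $\gamma(nt,y)\equiv\sigma(y)^n\exp(f_n(y)e)$, where $f_n=\sum_{k=0}^{n-1}\mathcal T^kf$. Therefore
\[
b(nt,\cdot)=(\mathcal T^n-1)f_n .
\]
By the mean ergodic theorem, $f_n/n$ converges in $L^2(\mu)$ to a $\mathcal T$-invariant function. So the left side of \eqref{eq:superlinear} is $o(n)$. Hence $b(t,\cdot)$ vanishes almost everywhere, and by continuity it vanishes on $\Omega$. This proves \eqref{eq:claim}.

It follows that $\gamma(nt,y)=\gamma(t,y)^n$ for $t>0$ and $n\ge1$. Taking $n$ with $1\le nt\le2$, we see that $\gamma(t,y)\to1$ uniformly as $t\to0^+$. So $\gamma$ is continuous in $t$, by the cocycle identity. Put $d(y)=\log\gamma(1,y)$. Then $\gamma(t,y)=\exp(td(y))$ for positive rational $t$, hence for all $t\geq0$. The cocycle identity shows that $d$ is invariant under the flow $u_t$ and that the formula holds for all real $t$.

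Now replace $\phi$ by an element of $\Omega$. We obtain a bounded function $d:G\to\fI'_+$ with
\[
c_+(u_t,x)=\exp(td(x)).
\]
We have $d(x)\neq0$, because $xu_1H\neq xH$ and $\phi$ is injective on $G/H$.

\medskip\noindent{\it The vector $d(x)$ is an eigenvector.} By \eqref{eq:plus},
\[
d(xh)=e^{\alpha(h)}\Ad(c(h,x))\inv d(x)\qquad(h\in H).
\]
The set $c(H,x)$ is a net in $H'$. So Lemma~\ref{lem:fixed}, for the representation $e^{-\alpha}\Ad$ of $H'$, shows that $d(x)$ is an eigenvector of $H'$ with root $\alpha$. In particular $M_0'$ centralizes $d(x)$, and $d(xh)=d(x)$.

Thus $\alpha$ also occurs in $\fI'_+$. Applying the argument so far to $\phi'$ shows that if $\lambda$ is attained in $\fI'_+$ then it is attained in $\fI_+$. So the assumption made at the start always holds.

\medskip\noindent{\it The function $d$ is constant.} Let $g\in N_\pm$. Put $g_k=a^{-k}ga^k$ and $x_k=xa^k$, and let $k\to\pm\infty$, so that $g_k\to1$. We have $d(x_k)=d(x)$ and $d(x_kg_k)=d(xg)$. Pass to a convergent subsequence in the identity
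\[
c(u_1,x_k)\,c(u_{-1}g_ku_1,x_ku_1)=c(g_k,x_k)\,c(u_1,x_kg_k).
\]
By Theorem~\ref{thm:straight}(ii) we obtain $\exp(d(x))h_1=h_2\exp(d(xg))h_3$ with $h_1,h_2,h_3\in M_0'$. Since $h_2$ centralizes $d(xg)$ and $I'_+\cap H'=1$, we get $d(xg)=d(x)$. The subgroups $H$, $N_+$ and $N_-$ generate $G$. So $d$ is a constant, which we call $X'$.

\medskip\noindent{\it Centrality.} By Lemma~\ref{lem:inverse}, $c'(\exp tX',x')\in u_tH\cap I=u_tI_0$. Hence the pair $\big(\exp(\R X)I_0,\ \exp(\R X')I'_0\big)$ is preserved. By Lemma~\ref{lem:minimal}(b), for $\beta(v)>0$ we have
\[
[\fI\cap\fg_\beta,X]\subset(\R X\oplus\fI_0)\cap\fg_{\alpha+\beta}=0 .
\]
So $X$ is central in $\fI$. The same argument applies to $X'$.
\end{proof}

\subsection{A normal line}

\begin{proposition}\label{prop:line}
There are normal lines $L=\exp(\R Y)$ in $G$ and $L'=\exp(\R Y')$ in $G'$ such that
\[
c(\exp tY,x)\in\exp(tY')M_0'\qquad(t\in\R,\ x\in G).
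\]
\end{proposition}

\begin{proof}
Call a function $r(t,x)$ with values in $M'$ \emph{negligible} if $\|\log r(t,x)\|$ is bounded by a polynomial in $\log(2+|t|)$, uniformly in $x$. Products of negligible functions are negligible, and so are their conjugates by bounded functions.

The function $c_0(u_t,x)$ is negligible. To see this, take $h=a^n$ in \eqref{eq:zero}, with $n=\lceil\lambda\inv\log(2+|t|)\rceil$. This expresses $c_0(u_t,x)$ as a product of $2n+1$ elements from a bounded subset of the nilpotent group $H'$.

For fixed $g\in G$ we therefore have
\[
c(gu_tg\inv,x)=c(g,x)\,c(u_t,xg)\,c(g\inv,xgu_t)=\exp(t\,d_g(x))\,r_g(t,x),
\]
where $d_g(x)=\Ad(c(g,x))X'$, and $r_g$ is negligible with values in $I'$. The function $d_g$ is bounded and takes values in the center of $\fI'$. It is constant on cosets of $I$, because $c(g,xi)\in I'c(g,x)$ for $i\in I$.

The conjugates of $X$ span a nonzero ideal of $\fg$ inside the center of $\fI$. Choose a normal line in it, with generator $Y=\sum_js_j\Ad(g_j)X$ and root $\beta\ne0$. The summands commute, so $\exp tY=\prod_jg_ju_{s_jt}g_j\inv$. The cocycle identity gives
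\begin{equation}\label{eq:Y}
c(\exp tY,x)=\exp(t\,\eta(x))\,r(t,x),
\end{equation}
where $\eta=\sum_js_jd_{g_j}$ and $r$ is negligible.

For $g\in G$ we have $\exp(tY)g=g\exp(e^{-\beta(g)}tY)$, and so
\begin{equation}\label{eq:commute}
c(\exp tY,x)\,c(g,x\exp tY)=c(g,x)\,c(\exp(e^{-\beta(g)}tY),xg).
\end{equation}
Substitute \eqref{eq:Y} and let $t\to\infty$. The terms linear in $t$ must agree, which means that $\eta(xg)=e^{\beta(g)}\Ad(c(g,x))\inv\eta(x)$. Since $\eta$ is bounded and $c(G,x)$ is a net, Lemma~\ref{lem:fixed} shows that $\eta$ is a constant $Y'$, and that $\Ad(g')Y'=e^{\beta(g')}Y'$ for all $g'\in G'$.

With $g=a$, equation \eqref{eq:commute} now reads
\[
r(e^{-\beta(v)}t,xa)=c(a,x)\inv\,r(t,x)\,c(a,x\exp tY).
\]
So Lemma~\ref{lem:expansive} applies to the sequence $r(e^{-n\beta(v)}t,xa^n)$. As $r$ is negligible, the adjoints of its terms grow at most polynomially in $|n|$. Hence $r(t,x)\in H'\cap M'=M_0'$. Finally $Y'\ne0$, because $\phi$ is injective on $G/H$.
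\end{proof}

\subsection{Proof of Theorem \ref{thm:steptwo}}

By Proposition~\ref{prop:line} and Lemma~\ref{lem:inverse}, the pair $(LM_0,L'M_0')$ is preserved. Let $K$ and $K'$ be the cores of these subgroups. They are matched, by Proposition~\ref{prop:preserved}. We have $K=L\times(K\cap H)$, and $K$ is abelian by Lemma~\ref{lem:central}. The same holds for $K'$. A normal subgroup of $G$ contained in $KM_0=LM_0$ lies in $K$, so $Z(G/K,\pi)=1$.

It remains to make $\phi$ affine along $K$. For $k\in K$ and $m\in M$, define $\tau(k,m)\in\R$ by
\[
km\in m\exp(\tau(k,m)Y)M_0 .
\]
This is the $L$-coordinate of $m\inv km$, so it is additive in $k$. Define $\tau'$ in the same way for $G'$.

Let $\psi=\phi_x$ be a translate of $\phi$. All bounds in this paragraph are independent of $x$. Since $(K,K')$ is matched, there is a map $f:K\to K'$ with $\psi(k)\in f(k)B$. Let $m$ lie in the set $B_1$ of \eqref{eq:ample}. Then $\psi(km)\in f(k)B$, while Proposition~\ref{prop:line} gives $\psi(km)\in\psi(m)\exp(\tau(k,m)Y')M_0'$. Multiplying on the left by $f(k)\inv$, we find
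\[
\psi(m)\exp\big([\tau(k,m)-\tau'(f(k),\psi(m))]\,Y'\big)\in BM_0'.
\]
So $\tau(k,m)-\tau'(f(k),\psi(m))$ is bounded. Now let
\[
q=f(k_1k_2)f(k_1)\inv f(k_2)\inv\qquad(k_1,k_2\in K).
\]
By additivity $\tau'(q,\psi(m))$ is bounded, so $q\,\psi(B_1)\subset BM_0'$. The set $\psi(B_1)$ is ample and the core of $M_0'$ is trivial. By Lemma~\ref{lem:poly}(b), $q$ is bounded. Thus $f$ is a map of vector groups with bounded additive defect. It is therefore at bounded distance from the additive map $k\mapsto\lim2^{-n}f(2^nk)$. This map is locally bounded, hence linear.

Returning to $\phi$, we have found homomorphisms $D^x:K\to K'$ and a single bounded set $B$ with
\[
\phi(kx)\in D^x(k)\phi(x)B\qquad(k\in K,\ x\in G).
\]
For fixed $x$ and $y$, the distance from $\phi(kx)$ to $\phi(ky)$ is bounded in $k$. So $D^x=D^y$, and we call this map $D$. It is injective because $\phi$ is a quasi-isometry, and surjective because $(K,K')$ is matched. Choose a representative $x$ in each coset of $K$. Then $kx\mapsto D(k)\phi(x)$ is a level map at bounded distance from $\phi$, and it is affine along $K$. \qed

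\section{Step III}

In this section we finish the proof of Theorem~\ref{thm:level}. We no longer assume $Z=1$.

\subsection{Averaging translates}

Let $V$ be an abelian normal subgroup of $G'$. Each coset of $V$ is an affine space. So a bounded function with values in one coset has a barycenter with respect to any mean.

\begin{lemma}[Averaging]\label{lem:average}
Let $\phi:G\to G'$ be coarsely Lipschitz, with $\phi(1)=1$. Let $I$ be a subgroup of $G$ such that
\[
c(g,ix)\in Vc(g,x)\qquad(i\in I,\ g,x\in G).
\]
Let $\nu$ be a right invariant mean on $I$, and let $\psi(x)$ be the $\nu$-barycenter of $i\mapsto\phi_i(x)$. Then $\psi$ is coarsely Lipschitz and agrees with $\phi$ modulo $V$. Its restriction to $I$ is a continuous homomorphism, and $\psi(ix)=\psi(i)\psi(x)$ for $i\in I$ and $x\in G$.
\end{lemma}

\noindent If $\phi$ is Borel, $\nu$ need only be defined on bounded Borel functions.

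\begin{proof}
Let $\tilde c(g,x)$ be the barycenter of $i\mapsto c(g,ix)$. Multiplication $Vg_1'\times Vg_2'\to Vg_1'g_2'$ is an affine map. Hence $\tilde c$ satisfies the cocycle identity, and it is the cocycle of $\psi=\tilde c(\cdot,1)$. It is bounded when $g$ is bounded. Right invariance of $\nu$ gives $\tilde c(g,ix)=\tilde c(g,x)$. Therefore
\[
\psi(ix)=\tilde c(i,1)\,\tilde c(x,i)=\psi(i)\psi(x).
\]
So $\psi|_I$ is a locally bounded homomorphism. The limit points of $\psi(i)$ as $i\to1$ form a compact subgroup of $G'$. This subgroup is trivial, so $\psi|_I$ is continuous.
\end{proof}

\subsection{Enlarging the affine subgroup}

\begin{proposition}\label{prop:enlarge}
Let $K\subset I$ be normal subgroups of $G$, with $K\subset M$. Suppose that a level map $\phi$ is affine along $K$, and that $\bar\phi:G/K\to G'/K'$ is affine along $I/K$. Then some level map $G\to G'$ is affine along $I$.
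\end{proposition}

\begin{proof}
We may assume $\phi(1)=1$. Let $D:K\to K'$ and $\bar D:I/K\to I'/K'$ be the two isomorphisms. We will modify $\phi$ so that Lemma~\ref{lem:average} applies, with $V$ the center of $K'$.

The group $\Inn(\fk')=\Ad(K')|_{\fk'}$ is a normal unipotent algebraic subgroup of $\Aut(\fk')$. So it is the kernel of an algebraic linear representation $\varrho$ of $\Aut(\fk')$. Let $i_t$ be a one parameter subgroup of $I$, and let $i'_t$ be a one parameter subgroup of $I'$ lifting $\bar D(i_tK)$. Since $\phi(i_t)\in K'i'_t$, equation \eqref{eq:Dx} gives
\[
\varrho\big(\Ad(i'_t)\inv D\Ad(i_t)D\inv\big)=\varrho\big(D_{i_t}D\inv\big).
\]
The entries on the left are exponential polynomials in $t$. The right side is bounded, by Lemma~\ref{lem:affine}(a). So both sides are the identity. Since $\phi(i_tx)\in K'i'_t\phi(x)$, a second use of \eqref{eq:Dx} gives
\[
D_{ix}\in\Inn(\fk')D_x\qquad(i\in I,\ x\in G).
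\]

Choose a representative $x_0$ in each coset $Ix$, taking $1$ for the coset $I$. Let $\sigma:\Inn(\fk')\to K'$ be a continuous section with $\sigma(1)=1$, and put $w(x)=\sigma(D_xD_{x_0}\inv)$. This function is bounded, by Lemma~\ref{lem:affine}(a), and $w(kx)=w(x)$ for $k\in K$. Replace $\phi(x)$ by $\phi(x)w(x)$. The new map is still affine along $K$, with the same $D$ and the same $\bar\phi$, and now
\[
D_{ix}=D_x\qquad(i\in I,\ x\in G).
\]

By the second equation in \eqref{eq:Dx}, $c(g,ix)$ and $c(g,x)$ now induce the same automorphism of $K'$. They also agree modulo $K'$, because $\bar\phi$ is affine along $I/K$. Hence they agree modulo the center $V$ of $K'$.

Since $I$ is solvable, it has a right invariant mean defined on all bounded functions. Let $\psi$ be the map given by Lemma~\ref{lem:average}. For $k\in K$ we have $\phi_i(k)=D_i(k)=D(k)$, so $\psi|_K=D$. Also $\psi$ induces $\bar\phi$ on $G/K$, so $\psi|_I$ induces $\bar D$ on $I/K$. Therefore $\psi|_I$ is an isomorphism onto $I'$, and $\psi$ is affine along $I$. It is a level map by Lemma~\ref{lem:affine}(b).
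\end{proof}

\subsection{The hypercenter}

Step~II gives no information inside $Z$. There we use Pansu's theorems \cite{P1,P2}: the asymptotic cone of a simply connected nilpotent Lie group is its associated Carnot group, and a bilipschitz homeomorphism of Carnot groups is differentiable almost everywhere, with differential a graded isomorphism.

Let $Z\to Z'$ be a quasi-isometry, and let $f$ be its composition with the projection to the vector group $Z'/[Z',Z']$. Consider the first layer of the differential of the induced map of cones at one point of differentiability. We obtain a homomorphism $D:Z\to Z'/[Z',Z']$ inducing an isomorphism on $Z/[Z,Z]$, together with points $z_n\in Z$ and radii $R_n\to\infty$, such that
\begin{equation}\label{eq:pansu}
F_n(z):=f(z_nz)-f(z_n)-D(z)=o(R_n)\quad\text{uniformly for }|z|\le2R_n .
\end{equation}
Here $|z|$ is the distance from $1$ to $z$ in $Z$.

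\begin{proposition}\label{prop:bottom}
If there is a level map $G\to G'$, then there is a level map $G/[Z,Z]\to G'/[Z',Z']$ which is affine along $Z/[Z,Z]$.
\end{proposition}

\begin{proof}
We may assume $Z\ne1$. By Corollary~\ref{cor:Z} and Lemma~\ref{lem:matched}(d), there is a Borel level map that sends $1$ to $1$ and descends to $G/Z$. It restricts to a quasi-isometry $Z\to Z'$, to which we apply \eqref{eq:pansu}. Let $\phi:G\to G'/[Z',Z']$ be its composition with the projection, so that $f=\phi|_Z$. Then $\phi$ satisfies the hypothesis of Lemma~\ref{lem:average}, with $I=Z$ and $V=Z'/[Z',Z']$.

We choose the mean as follows. Let $w_n$ be the probability density on $Z$ proportional to $\max(R_n-|z|,0)$. Haar measure on $Z$ is bi-invariant and doubling. So for each $z_0\in Z$,
\[
\int|w_n(zz_0\inv)-w_n(z)|\,dz=O(1/R_n).
\]
Hence the limit of $\int F(z_nz)w_n(z)\,dz$ along a nonprincipal ultrafilter is a right invariant mean on bounded Borel functions $F$. Let $\psi$ be the resulting average of $\phi$. For $z_0\in Z$,
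\begin{align*}
\psi(z_0)-D(z_0)&=\lim\int\big(F_n(zz_0)-F_n(z)\big)w_n(z)\,dz\\
&=\lim\int F_n(z)\big(w_n(zz_0\inv)-w_n(z)\big)\,dz=0
\end{align*}
by \eqref{eq:pansu}. Thus $\psi(zx)=D(z)\psi(x)$ for $z\in Z$. So $\psi$ factors through $G/[Z,Z]$, and the resulting map is affine along $Z/[Z,Z]$. On $G/Z$ it induces the same level map as $\phi$. By Lemma~\ref{lem:affine}(b) it is a level map.
\end{proof}

\subsection{Proof of Theorem \ref{thm:level}}

The assertion about $Z$ and $Z'$ is in Corollary~\ref{cor:Z}. Put $G_1=G/[Z,Z]$ and $G_1'=G'/[Z',Z']$, and let $M_1=M/[Z,Z]$. Consider the normal subgroups $K\subset M_1$ of $G_1$ such that $Z(G_1/K,\pi)=1$ and some level map $\phi:G_1\to G'_1$ is affine along $K$. By Proposition~\ref{prop:bottom}, $Z/[Z,Z]$ is one of them. Choose one of largest dimension.

Suppose $K\ne M_1$, and apply Theorem~\ref{thm:steptwo} to $\bar\phi:G_1/K\to G'_1/K'$. We obtain a normal subgroup $I$ with $K\subsetneq I\subset M_1$ and $Z(G_1/I,\pi)=1$, and a map derived from $\bar\phi$ which is affine along $I/K$. By Lemma~\ref{lem:affine}(c), this map is induced by a level map that is affine along $K$. Proposition~\ref{prop:enlarge} then gives a level map that is affine along $I$, contrary to the choice of $K$.

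So $K=M_1$. Then $K'=M'_1$ by Lemma~\ref{lem:matched}(c), and $\bar\phi$ is the identity map of $W$, which is affine along $W$. Proposition~\ref{prop:enlarge} with $I=G_1$ gives a level map that is affine along $G_1$. The associated isomorphism $G_1\to G'_1$ preserves height. \qed

\section{Deduction of classification results}\label{sec:deduction}

We now combine Theorem~\ref{thm:level} with Theorem~\ref{thm:O}. All height functions in this section are canonical.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Among compactly generated locally compact groups, being both amenable and unimodular is a quasi-isometry invariant \cite[\S4.F]{CH}. So $G'$ is unimodular. Let $\phi:G\to G'$ be a quasi-isometry with quasi-inverse $\phi'$. Then
\[
F(x,x')=(\phi'(x'),\phi(x))
\]
is a self quasi-isometry of the unimodular group $G\times G'$, whose canonical height function is $\pi\times\pi'$. Apply Theorem~\ref{thm:O}(a) to $F$ and restrict to the two factors. We find linear maps $A:W\to W'$ and $A':W'\to W$ such that $\pi'\circ\phi-A\circ\pi$ and $\pi\circ\phi'-A'\circ\pi'$ are bounded. Since $\phi$ and $\phi'$ are quasi-inverse, $A$ and $A'$ are inverse. Thus $\phi$ is height respecting, and Theorem~\ref{thm:level} applies.
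\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:abelian}]
Let $G'$ be quasi-isometric to $G$. By Theorem~\ref{thm:main}, $Z'$ is quasi-isometric to the abelian group $Z$. By Pansu's theorems its associated Carnot group is abelian, so $Z'$ is abelian. Hence $[Z,Z]$ and $[Z',Z']$ are trivial, and Theorem~\ref{thm:main} gives $G\cong G'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:polycyclic}]
A cocompact lattice in $G\rtimes T$ is quasi-isometric to $G$, and so to $\Gamma$. Conversely, let $\Gamma'$ be a finitely generated group quasi-isometric to $\Gamma$. By Theorem~\ref{thm:O}(b) it is virtually polycyclic. So a finite index subgroup of $\Gamma'$ is a cocompact lattice in a simply connected solvable Lie group $S'$. The real shadow of $S'$ is quasi-isometric to $G$, hence isomorphic to $G$ by Theorem~\ref{thm:abelian}. Therefore $S'$ embeds in $G\rtimes T$ as a closed cocompact subgroup.
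\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:anosov}]
Let $N$ be the nilpotent Lie group containing $\Lambda$, and let $G_A=N\rtimes\R$, where $t$ acts by $\exp(t\delta_A)$. Let $C$ be the closure of the group generated by $A_e$. It is compact, and $\Lambda\rtimes_A\Z$ is a cocompact lattice in $N\rtimes(\R\times C)$. So $\Lambda\rtimes_A\Z$ is quasi-isometric to $G_A$.

The group $G_A$ is completely solvable. It is unimodular because $|\det A|=1$, and it has trivial center because $\delta_A$ is invertible. By Theorem~\ref{thm:abelian}, the two groups in the corollary are quasi-isometric exactly when $G_A\cong G_{A'}$. The derived algebra of $\fg_A$ is $\fn$, and the factor $\R$ is a Cartan subalgebra. Cartan subalgebras of a solvable Lie algebra are conjugate. So an isomorphism $\fg_A\to\fg_{A'}$ can be chosen to respect both factors, and this is the stated condition.
\end{proof}

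\end{document}
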